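\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{On type II blow up at the boundary for the critical NLW on domains in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the focusing energy critical wave equation $\Box u=u^5$ on a three dimensional domain has smooth solutions which form a type II singularity at a prescribed \emph{boundary} point. This holds for the Dirichlet condition on any open set with an interior cone at that point, and for Neumann and mixed conditions on Lipschitz domains. At a $C^1$ boundary point the energy can be arbitrarily close to that of the ground state. The singularity consists of one bubble which runs into the boundary. It is driven by plane waves and concentrates at a doubly exponential rate, so that its interaction with the boundary vanishes to infinite order.
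\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be open. We study singularities of the focusing energy critical wave equation
\begin{equation}\label{eq:main}
\Box u=(\partial_T^2-\triangle)u=u^5,\qquad u=u(T,X)\in\R,\quad X\in\Omega .
\end{equation}
The boundary condition is encoded by a space $\V$ of one of the following two kinds.
\begin{itemize}
\item[(D)] $\Omega$ is an arbitrary open set and $\V=H^1_0(\Omega)$.
\item[(N)] $\Omega$ is a Lipschitz domain with compact boundary, and $\V$ consists of the functions in $H^1(\Omega)$ whose trace vanishes on a given closed set $\Sigma\subset\partial\Omega$. This is the Neumann condition if $\Sigma=\emptyset$, and a mixed condition in general.
\end{itemize}
A \emph{smooth solution} on an interval $I$ is a function $u\in C^\infty(I;\V\cap L^\infty(\Omega))$ such that
\[
\int_\Omega \big(\partial_T^2u\,\varphi+\nabla u\cdot\nabla\varphi\big)\,dX=\int_\Omega u^5\varphi\,dX\qquad\text{for all }\varphi\in\V .
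\]
Such a solution is determined by its data at any one time. By elliptic regularity it belongs to $C^\infty(I\times\Omega)$. It belongs to $C^\infty(I\times\overline\Omega)$ if the boundary is smooth and the condition is purely Dirichlet or purely Neumann. Its energy
\[
E(u,\partial_Tu)=\int\Big[\frac12|\nabla_{T,X}u|^2-\frac16u^6\Big]dX
\]
is conserved. A singularity is of \emph{type II} if $\|\nabla_{T,X}u(T)\|_{L^2}$ stays bounded as it is approached.

On $\R^3$ the known type II singularities arise by concentration of the ground state
\[
W(x)=\Big(1+\frac{|x|^2}{3}\Big)^{-\frac12},\qquad -\triangle W=W^5,\qquad W_\lambda(x)=\lambda^{-\frac12}W(x/\lambda).
\]
The first examples are due to Krieger, Schlag and Tataru \cite{KST}. By finite speed of propagation they can be placed at any \emph{interior} point of $\Omega$, where the boundary plays no role. This leaves the question whether a type II singularity can form \emph{on} the boundary. For a bubble which tends to a boundary point, the boundary meets the light cone at all times up to the singularity, and finite speed of propagation no longer helps.

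When the boundary is flat one can use reflection. A solution on $\R^3$ which is even across a plane solves the Neumann problem in a half space, and an odd one solves the Dirichlet problem. In the Dirichlet case this requires a collision of bubbles of opposite signs. Such collisions were recently constructed by Kadar \cite{Ka} in three dimensions, and by Collot and Li \cite{CL} in four. To our knowledge, no boundary singularity has been constructed beyond the flat setting.

We show that boundary singularities exist with essentially no condition on the geometry. We place the singularity at $T=0$ and work with $T>0$; time reversal gives blow up forward in time. For $0<\ell<1$ and small $t,T>0$ put
\begin{equation}\label{eq:rate}
\begin{gathered}
\gamma=(1-\ell^2)^{-\frac12},\qquad \lambda(t)=\exp\big(-e^{1/t}\big),\\
Q(T,X)=W_{\lambda(T/\gamma)}\big(X_1,X_2,\gamma(X_3-\ell T)\big).
\end{gathered}
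\end{equation}

\begin{thm}\label{thm:main}
Let $(\Omega,\V)$ be as in {\rm(D)} or {\rm(N)}, and let $0\in\partial\Omega$. Assume that for some $r_0>0$ and $0\le\kappa<1$
\begin{equation}\label{eq:cone}
\{X:\ 0<|X|<r_0,\ X_3>\kappa|X|\}\subset\Omega .
\end{equation}
Let $\kappa<\ell<1$ and $\eps_0>0$. Then there are a smooth solution $u$ of \eqref{eq:main} on an interval $(0,T_0]$ and a pair $(u_0^*,u_1^*)\in\V\times L^2(\Omega)$ of norm at most $\eps_0$ such that
\begin{equation}\label{eq:asym}
\|\nabla(u-Q-u_0^*)\|_{L^2(\Omega)}+\|\partial_Tu+\ell\,\partial_{X_3}Q-u_1^*\|_{L^2(\Omega)}\longrightarrow0
\end{equation}
as $T\to0$. The solution is supported in $|X|\le\eps_0$ and is bounded outside every neighbourhood of $(T,X)=(0,0)$. Its energy is $\gamma E(W,0)+E(u_0^*,u_1^*)$, where $E(W,0)$ is computed on $\R^3$.
\end{thm}

Thus $u$ has a type II singularity at the boundary point $0$, and no other singularity.

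\begin{cor}\label{cor:main}
Let $\Omega$ be a Lipschitz domain with compact boundary, with the Dirichlet, Neumann or a mixed condition. Then every nonempty finite subset of $\partial\Omega$ is the blow up set of a smooth type II solution. At a point near which $\partial\Omega$ is $C^1$, one point blow up occurs with every normal speed $\ell\in(0,1)$, and with energy arbitrarily close to $E(W,0)$.
\end{cor}

\begin{proof}
After a rigid motion, \eqref{eq:cone} holds at each boundary point for some $\kappa<1$. At a $C^1$ point it holds for every $\kappa>0$, with the inner normal as axis. Solutions with disjoint supports can be added.
\end{proof}

\begin{rem}
In case (D), nothing is assumed about $\partial\Omega$ apart from \eqref{eq:cone}. Curved boundaries, edges, corners and conical tips are all covered. The value $E(W,0)$ in the corollary is the threshold of the Kenig--Merle dichotomy on $\R^3$ \cite{KM}.
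\end{rem}

\subsection{Relation to other works}
Further type II solutions in the whole space were built in \cite{KS,DHKS,HR,J}. For the decomposition of general type II solutions into bubbles, see \cite{DKM,DJKM}. On domains, the defocusing equation is globally well posed by \cite{BLP,BP}, and radial focusing Neumann waves outside a ball are considered in \cite{DL}. Ben Said \cite{BS} bounds from below the energy concentrated at type II singularities for variable metrics, and lists the influence of Dirichlet, Neumann and mixed boundary conditions on blow up as an open question. Theorem~\ref{thm:main} settles one part of this for the flat metric: none of these conditions keeps singularities away from the boundary. For other equations there are results which exclude boundary blow up in certain regimes; see \cite{Ba} for the Schr\"odinger equation at critical mass and \cite{Heat} for type I blow up of the heat equation.

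Several ingredients of the proof come from earlier work.
\begin{itemize}
\item We improve an approximate solution by solving elliptic and wave equations in turn, and then solve for the remainder starting from the singularity. This is the scheme of \cite{KST}.
\item The closest version of that scheme is Kadar's \cite{Ka}. He works without symmetry and without explicit expansions, and he also allows an exponential rate. He cancels the projection of the error on the scaling mode by adding a free wave, and he integrates the two exponential modes in opposite time directions. We use both devices.
\item Our energy functional contains a localised virial term, as in \cite{RS,J}, and a localised momentum, as in \cite{MM}.
\end{itemize}
What is new is an approximate solution which lives on one side of a null plane and is negligible at the boundary to all orders. We combine it with a linear estimate that needs neither orthogonality conditions nor boundary regularity.

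\subsection{Overview of the paper}
We work in the rest frame $(t,x)$ of the bubble. There the part of the boundary which meets the light cone lies in a region $x_3\le-ct$. A bubble with prescribed scale has to be driven by incoming radiation. For a radial solution this radiation has size about $\lambda(t+|x|)^{1/2}$, which is large at the boundary. We use instead free waves built from functions of $t+x_3$. They remove all four obstructions coming from the kernel of the linearised operator, so no parameter has to be modulated. Bounds by powers of $\lambda(t+x_3)$ are preserved by the retarded propagator. For the rate \eqref{eq:rate}, the quantity $\lambda((1-c)t)$ is smaller than every power of $\lambda(t)$. Hence the approximate solution can be cut off before it reaches the boundary.

Section 2 introduces function classes which express this one-sided bound, and solves the model problems. Section 3 constructs the approximate solution. The boundary enters in Section 4. Section 5 contains the linear estimate, and Section 6 produces an exact solution in the light cone. In Section 7 we return to the original frame and prove Theorem~\ref{thm:main}.

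\subsection{Further remarks}
The very fast rate is used in an essential way. We make no claim about polynomial rates at curved boundary points, about outward cusps, or about the stability of these solutions.

\section{Function classes and the model problems}

In this section and the next there is no boundary. We use coordinates $(t,x)\in\R^{1+3}$ and write
\[
r=|x|,\qquad s=t+x_3,\qquad \Gamma=\{t>0,\ r\le2t\}.
\]
Let $\lambda$ be given by \eqref{eq:rate} for $0<t\le\frac1{10}$, and set $\lambda=0$ for $t\le0$. Continue it smoothly to $t>\frac1{10}$ so that $\omega=\lambda'/\lambda$ is nonincreasing and at least $100$. Put $\delta=1/\omega$, so that $\delta\le t/10$. Unless another argument is shown, $\lambda,\omega,\delta$ are evaluated at $t$. Implicit constants may depend on an upper bound for $t$.

Since $\omega=t^{-2}e^{1/t}$ for small $t$, we have
\begin{equation}\label{eq:tame}
\begin{gathered}
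|\omega^{(j)}|\lesssim\omega^{j+1},\qquad \omega(t)\lesssim_\eps\lambda(3t)^{-\eps}\quad(\eps>0),\\
\lambda(t')\sim\lambda(t),\quad\omega(t')\sim\omega(t)\qquad\text{if }|t'-t|\le2\delta(t),
\end{gathered}
\end{equation}
as well as
\begin{equation}\label{eq:flat}
\lambda(\theta t)=O(\lambda(t)^\infty)\qquad(0<\theta<1).
\end{equation}
Here $O(\lambda^\infty)$ means $O(\lambda^M)$ for every $M$.

Fix a smooth radial function $0\le\chi_0\le1$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. We use it in one and in three variables. Put
\[
\chi=\chi_0(\omega x),\qquad \rho=(\lambda^2+r^2)^{\frac12},\qquad V=5W_\lambda^4 .
\]
Let $0\le\psi\le1$ be a smooth function of $x/t$ which equals $1$ for $r\le\frac32t$ and is supported in $r<2t$.

\begin{defn}
Let $m>0$ and $\sigma\in\R$. A function $f\in C^\infty(\Gamma)$ belongs to $S^m_\sigma$ if, for all $j$, $\alpha$ and $0<\eps<m$,
\begin{equation}\label{eq:class}
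|\partial_t^j\partial_x^\alpha f|\lesssim_{j,\alpha,\eps}\lambda(s)^{m-\eps}\rho^{-\sigma-|\alpha|}.
\end{equation}
In particular $f=0$ where $s\le0$. We put $S^\infty=\bigcap_mS^m_0$.
\end{defn}

On $\Gamma$ we have $s\le3t$. By \eqref{eq:tame}, powers of $\omega$ and of $1/t$ can therefore be absorbed into $\lambda(s)^{-\eps}$. This has the following consequences.
\begin{itemize}
\item In the region $r\le2\delta$ one may replace $\lambda(s)$ by $\lambda(t)$ in \eqref{eq:class}.
\item In the region $r\ge\delta$ all powers of $\rho$ in \eqref{eq:class} are irrelevant.
\item The classes are preserved by $\partial_t$, and by multiplication with $\chi$ or $\psi$.
\end{itemize}
We have $\chi W_\lambda\in S^{1/2}_1$ and $\chi V\in S^2_4$. The classes grow when $m$ decreases or $\sigma$ increases. Since $\lambda(s)\lesssim\rho$ on $\Gamma$, we also have
\begin{equation}\label{eq:rules}
S^m_\sigma\cdot S^{m'}_{\sigma'}\subset S^{m+m'}_{\sigma+\sigma'},\qquad S^{m+a}_{\sigma+a}\subset S^m_\sigma\quad(a\ge0).
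\end{equation}

Let $\Box^{-1}$ be the retarded solution operator,
\begin{equation}\label{eq:ret}
\Box^{-1}R(t,x)=\frac1{4\pi}\int_{|x-z|<t}\frac{R(t-|x-z|,z)}{|x-z|}\,dz .
\end{equation}

\begin{lem}\label{lem:wave}
If $R\in S^m_1$ is smooth for $t>0$ and supported in $\Gamma$, then $v=\Box^{-1}R\in S^m_0$.
\end{lem}

\begin{proof}
The point is that $t-|x-z|+z_3\le t+x_3$ and that $\lambda$ increases. Hence, for all $x$,
\[
|\partial_t^jv|\lesssim\lambda(s)^{m-\eps}\int_{|z|\le2t}\frac{dz}{|z||x-z|}\lesssim\lambda(s)^{m-\eps}.
\]
For the spatial derivatives we use $\triangle\partial_t^jv=\partial_t^{j+2}v-\partial_t^jR$ and the interior estimate
\begin{equation}\label{eq:interior}
d^{|\alpha|}|\partial^\alpha f(x)|\lesssim\sup_{B(x,d)}|f|+\sum_{|\alpha'|<|\alpha|}d^{2+|\alpha'|}\sup_{B(x,d)}|\partial^{\alpha'}\triangle f| .
\end{equation}
Take $d=\frac12\min(\rho,\delta(s))$. On $B(x,d)$ the functions $\rho$ and $\lambda(s)$ vary by bounded factors, and $d^{-1}\lesssim\rho^{-1}\lambda(s)^{-\eps}$. Induction on $|\alpha|$, for all $j$ at once, gives the claim.
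\end{proof}

We recall two classical facts about $\mathcal L=-\triangle-5W^4$; see \cite{BE,DM}.
\begin{itemize}
\item On $L^2(\R^3)$ it has exactly one negative eigenvalue $-\nu^2$, which is simple, and the rest of its spectrum is $[0,\infty)$. The normalised eigenfunction $Y$ decays exponentially together with its derivatives.
\item Its kernel in $\dot H^1(\R^3)$ is spanned by $Z_0=\frac12W+y\cdot\nabla W$ and $Z_i=\partial_iW$, $i=1,2,3$.
\end{itemize}

\begin{lem}\label{lem:ell}
Let $e\in S^m_{5/2}$ with $m\ge2$. There are smooth functions $v(t,x)$ and $p(t,x)=c_0(t)+\sum_{i=1}^3c_i(t)x_i$ such that
\[
(-\triangle-V)v=Vp-\chi e .
\]
The function $v$ obeys the bounds of $S^m_{1/2}$ for $r\le2\delta$, and
\begin{equation}\label{eq:cbounds}
|c_0^{(j)}|\lesssim\lambda^{m-\frac12-\eps},\qquad|c_i^{(j)}|\lesssim\lambda^{m-\frac32-\eps}\quad(i=1,2,3).
\end{equation}
If moreover $|e|\le A(t)\rho^{-5/2}$ for $r\le2\delta$, then $|v|+|p|\lesssim A\lambda^{-3/2}\rho$.
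\end{lem}

\begin{proof}
Let $C_\sigma$ be the space of continuous functions on $\R^3$ with finite norm $\sup\langle y\rangle^\sigma|f|$. Then $(-\triangle)^{-1}:C_{5/2}\to C_{1/2}$ is bounded. The operator $Jf=(-\triangle)^{-1}(5W^4f)$ satisfies $Jf=O(\langle y\rangle^{-1})$ and $\nabla Jf=O(\langle y\rangle^{-2})$ for $f\in C_{1/2}$. So $J$ is compact on $C_{1/2}$, and the kernel of $1-J$ is spanned by $Z_0,\dots,Z_3$.

The four independent functionals $f\mapsto\int5W^4Z_if$ vanish on the range of $1-J$. By the Fredholm alternative they characterise it. Hence for $F\in C_{5/2}$ with $\int FZ_i=0$, $i=0,\dots,3$, the equation $\mathcal L\tilde v=F$ has a solution in $C_{1/2}$ which depends linearly and boundedly on $F$.

Put $y_0=1$. The matrix $\int5W^4y_iZ_{i'}$ is diagonal by parity. Its diagonal entries are $-\frac12\int W^5$ for $i=0$ and $-\int W^5$ otherwise. We therefore obtain a bounded linear map $f\mapsto(\tilde v,\tilde c)$ from $C_{5/2}$ to $C_{1/2}\times\R^4$ with
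\[
\mathcal L\tilde v=5W^4\sum_{i=0}^3\tilde c_iy_i-f .
\]
Apply it at each time to $f(t,y)=\lambda^2(\chi e)(t,\lambda y)$. Set $v(t,x)=\tilde v(t,x/\lambda)$, $c_0=\tilde c_0$, and $c_i=\tilde c_i/\lambda$ for $i\ge1$.

The time derivative at fixed $y$ is $\partial_t+\omega x\cdot\nabla_x$. So all the functions $\langle y\rangle^{|\alpha|}\partial_y^\alpha\partial_t^jf$ are $O(\lambda^{m-1/2-\eps})$ in $C_{5/2}$. The map does not depend on $t$, which gives \eqref{eq:cbounds} and the bounds for $\partial_t^j\tilde v$ in $C_{1/2}$. The $y$-derivatives are controlled by \eqref{eq:interior} with $d=\langle y\rangle/2$. As $\rho=\lambda\langle y\rangle$, these are the asserted bounds for $v$. In the last statement, $\|f\|_{C_{5/2}}\le A\lambda^{-1/2}$.
\end{proof}

The affine function $p$ will be realised as the Taylor polynomial of a free wave.

\begin{lem}\label{lem:plane}
Let $p$ be as in Lemma~\ref{lem:ell}, and extend the $c_i$ by zero to $t\le0$. Put $F=c_3-c_0'$ and
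\[
P=c_0(s)+x_1c_1(s)+x_2c_2(s)+x_3F(s)-\tfrac12(x_1^2+x_2^2)F'(s).
\]
Then $\Box P=0$ and $P\in S^{m-3/2}_{-1}$. For $r\le2\delta$, the difference $P-p$ obeys the bounds of $S^{m-3/2}_{-2}$.
\end{lem}

\begin{proof}
The first three terms are free waves. Also $\Box(x_3F(s))=-2F'(s)$, and $\Box$ applied to the last term gives $2F'(s)$. By \eqref{eq:cbounds}, all derivatives of $P$ are $O(\lambda(s)^{m-3/2-\eps})$. Moreover $|\partial_t^jP|\lesssim\lambda(s)^{m-3/2-\eps}(\lambda(s)+r)$, so $P\in S^{m-3/2}_{-1}$. Finally $P(t,0)=c_0$ and $\partial_iP(t,0)=c_i$, and Taylor's formula gives the last claim.
\end{proof}

\section{Construction of a one-sided approximate solution}

\begin{prop}\label{prop:approx}
There are $t_*>0$ and a smooth function $U$ on $\Gamma\cap\{t\le t_*\}$ with the following properties.
\begin{enumerate}
\item[(i)] $U-\chi W_\lambda\in S^{1/2}_{-1}$.
\item[(ii)] $|5U^4-V|\lesssim\omega^2$.
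\item[(iii)] For $r\le\frac32t$, the error $\Box U-U^5$ and all its derivatives are $O(\lambda(t)^\infty)$.
\item[(iv)] For every $c>0$, the function $U$ and all its derivatives are $O(\lambda(t)^\infty)$ in the region $x_3\le-ct$.
\end{enumerate}
\end{prop}

There is no $\eps$-loss in (ii). This is needed in Section 5.

\begin{proof}
Write $e(U)=\Box U-\psi U^5$.

\smallskip
\textbf{Step 1}: \emph{The first approximation.} The function
\[
R_0=\Box(\chi W_\lambda)-\chi W_\lambda^5=\partial_t^2(\chi W_\lambda)-[\triangle,\chi]W_\lambda
\]
is radial, is supported in $r\le2\delta$ and belongs to $S^{1/2}_1$. It satisfies $|\partial_t^jR_0|\lesssim\omega^{j+2}\lambda^{1/2}\rho^{-1}$. Let $v_0=-\Box^{-1}R_0\in S^{1/2}_0$.

Both $\delta$ and $\omega^{j+2}\lambda^{1/2}$ increase for small $t$. So \eqref{eq:ret} gives $|\partial_t^jv_0|\lesssim\omega^{j+1}\lambda^{1/2}$. The equation for $v_0$ then shows that $|\triangle\partial_t^jv_0|\lesssim\omega^{j+2}\lambda^{1/2}r^{-1}$ for $r\le2\delta$. As $v_0$ is radial, one integration yields $|\nabla\partial_t^jv_0|\lesssim\omega^{j+2}\lambda^{1/2}$ there.

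We subtract a plane wave and set $\phi_0(t,x)=v_0(t,x)-v_0(s,0)$, with $v_0=0$ for nonpositive times. Then $\phi_0(t,0)=0$, and hence
\begin{equation}\label{eq:phi0}
|\partial_t^j\phi_0|\lesssim\omega^{j+2}\lambda^{\frac12}r\qquad(r\le2\delta).
\end{equation}
Using $\Box\phi_0=-R_0$ and \eqref{eq:interior} with $d\sim\rho$, we get the bounds of $S^{1/2}_{-1}$ for $r\le\delta$. For $r\ge\delta$ they follow from $\phi_0\in S^{1/2}_0$. Thus $\phi_0\in S^{1/2}_{-1}$.

Put $U^{(2)}=\chi W_\lambda+\phi_0$. Its error is
\[
e(U^{(2)})=\chi W_\lambda^5-\psi(\chi W_\lambda+\phi_0)^5\in S^{5/2}_3\subset S^2_{5/2},
\]
and it is supported in $\Gamma$. By \eqref{eq:phi0},
\begin{equation}\label{eq:e2}
|e(U^{(2)})|\lesssim\omega^2\lambda^{\frac52}\rho^{-3}\le\omega^2\lambda^2\rho^{-\frac52}\qquad(r\le2\delta).
\end{equation}

\smallskip
\textbf{Step 2}: \emph{The iterative step.} Let $m\ge2$. Suppose that $U=U^{(m)}$ is smooth for $t>0$, that $U-\chi W_\lambda\in S^{1/2}_{-1}$, and that $e=e(U)\in S^m_{5/2}$ is supported in $\Gamma$. We construct $w^{(m)}\in S^{m-3/2}_{-1}$ such that $U^{(m+1/2)}=U+w^{(m)}$ has the same properties with $m+\frac12$ in place of $m$.

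Let $v_1$ and $p$ be given by Lemma~\ref{lem:ell}, and let $P$ be given by Lemma~\ref{lem:plane}. Then
\[
e+(\Box-\chi V)(\chi v_1+P)=R-\chi V(P-p),
\]
where
\[
R=(1-\chi^2)e+\partial_t^2(\chi v_1)-[\triangle,\chi]v_1+(\chi-\chi^2)Vv_1 .
\]
All terms of $R$ except the second are supported in $r\ge\delta$. So $R\in S^m_{1/2}$, and $R$ is supported in $\Gamma$. By Lemma~\ref{lem:wave}, $v_2=-\Box^{-1}R\in S^m_0$. Put
\[
w=w^{(m)}=\chi v_1+P+v_2 .
\]
By \eqref{eq:rules}, $w\in S^{m-3/2}_{-1}\subset S^{1/2}_{-1}$. The new error is
\begin{align*}
e(U+w)={}&-\chi V(P-p)-\chi Vv_2-(5\psi U^4-\chi V)w\\
&-\psi\sum_{i=2}^5\binom5iU^{5-i}w^i .
\end{align*}
It is supported in $\Gamma$. Expanding $U^4$ shows that $5\psi U^4-\chi V\in S^2_2$. Also $U,w\in S^{1/2}_1$. Hence the four terms belong, in this order, to
\[
S^{m+1/2}_2,\qquad S^{m+2}_4,\qquad S^{m+1/2}_1,\qquad S^{2m-3/2}_1 .
\]
Since $m\ge2$, each of these classes is contained in $S^{m+1/2}_{5/2}$.

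\smallskip
\textbf{Step 3}: \emph{Summation.} Let $m$ run through $\frac52,3,\frac72,\dots$. As $a\to0$, the function $\chi_0(s/a)w^{(m)}$ tends to zero in each seminorm of $S^{m'}_{-1}$ with $m'\le m-2$. Indeed, one gains $\lambda(2a)^{1/4}$ and loses only powers of $a$. On the other hand $(1-\chi_0(s/a))w^{(m)}\in S^\infty$, because $s\ge a$ on its support. So Borel's diagonal argument gives numbers $a_m\to0$ for which
\[
\bar U=U^{(5/2)}+\sum_{m\ge5/2}\chi_0(s/a_m)w^{(m)}
\]
satisfies $\bar U-U^{(m)}\in S^{m-3/2}_{-1}$ for every $m$. Consequently $\bar e=e(\bar U)\in S^\infty$ on $\Gamma$.

\smallskip
\textbf{Step 4}: \emph{Removing the error away from the bubble.} Where $x_3>0$, a bound by powers of $\lambda(s)$ is weaker than the bound required in (iii). We therefore solve
\begin{equation}\label{eq:outer}
v=\Box^{-1}\Big((1-\chi)\psi\big[(\bar U+v)^5-\bar U^5-\bar e\big]\Big)
\end{equation}
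for $t\le t_*$, by Picard iteration starting from $v^{[0]}=0$. On the support of $(1-\chi)\psi$, all derivatives of $\bar U$ are $O(\lambda(s)^{1/4})$. For small $t_*$ we have $|\bar U|,|\bar e|\le1$ there. The derivatives of $(1-\chi)\psi$ are $O(\lambda(s)^{-\eps})$.

Let $\|f\|_{(m)}=\sup|f|/\lambda(s)^m$. As in the proof of Lemma~\ref{lem:wave},
\[
\|\Box^{-1}f\|_{(m)}\le\tfrac12t_*^2\|f\|_{(m)},
\]
with a constant independent of $m$. So for one small $t_*$ the iterates satisfy $|v^{[n]}|\le1$ and converge in every norm $\|\cdot\|_{(m)}$. For space-time derivatives, induction on $|\alpha|$ gives
\[
\|\partial^\alpha v^{[n+1]}\|_{(m)}\le\tfrac12\|\partial^\alpha v^{[n]}\|_{(m)}+C_{\alpha,m}
\]
for all $m$. Thus the limit $v$ belongs to $S^\infty$ for $t\le t_*$.

\smallskip
\textbf{Step 5}: \emph{Verification of {\rm(i)--(iv)}.} Put $U=\bar U+v$. Property (i) is clear. Property (iv) follows from (i) and \eqref{eq:flat}, since $s\le(1-c)t$ in that region. For $r\le\frac32t$, \eqref{eq:outer} gives
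\[
\Box U-U^5=\chi\big[\bar e-(\bar U+v)^5+\bar U^5\big].
\]
The bracket is in $S^\infty$, and $\lambda(s)\sim\lambda(t)$ on the support of $\chi$. This proves (iii).

For $r\ge\delta$ both $U$ and $V$ are bounded, so (ii) holds there. For $r\le\delta$ write
\[
U-W_\lambda=(\phi_0+v_1+p)+(P-p)+w',
\]
where $v_1,p,P$ come from the step $m=2$ and $w'\in S^1_{-1}$. By \eqref{eq:phi0}, \eqref{eq:e2} and the last statement of Lemma~\ref{lem:ell}, the first bracket is $O(\omega^2\lambda^{1/2}\rho)$. The other two terms are $O(\lambda^{1/2-\eps}\rho^2)$ and $O(\lambda^{1-\eps}\rho)$. Since $W_\lambda^3\lesssim\lambda^{3/2}\rho^{-3}$ and $\rho\ge\lambda$, we obtain
\[
|U^4-W_\lambda^4|\lesssim W_\lambda^3|U-W_\lambda|+|U-W_\lambda|^4\lesssim\omega^2 .\qedhere
\]
\end{proof}

\section{Setting up the perturbative problem}

We now bring in the boundary. Let $(t,x)$ be the rest frame of the bubble,
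\[
t=\gamma(T-\ell X_3),\qquad x=\big(X_1,X_2,\gamma(X_3-\ell T)\big).
\]
The slices of $\R\times\Omega$ are
\[
\Omega_t=\{x:\ (x_1,x_2,\gamma(x_3+\ell t))\in\Omega\}.
\]
They are translates of $\Omega_0$. We identify function spaces over $\Omega_t$ with those over $\Omega_0$ by translation, and keep the notation $\V$. Under this identification the time derivative becomes
\[
\D=\partial_t-\ell\partial_3=\gamma^{-1}\partial_T .
\]
We write $g_t=\D g+\ell\partial_3g$. Integrals are over $\Omega_t$, and $\|\cdot\|$ is the norm of $L^2(\Omega_t)$.

\subsection{Cutting off the approximate solution}
Consider the compact set where $t=1$, $r\le1$ and $X_3\le\kappa|X|$. On it $|X|\le T$ and $T>0$, so
\[
x_3=\gamma(X_3-\ell T)\le-\gamma(\ell-\kappa)T<0 .
\]
By compactness, homogeneity and \eqref{eq:cone}, there are $\eta,c_*>0$ such that
\begin{equation}\label{eq:inside}
\{x:\ r\le(1+2\eta)t,\ x_3\ge-2c_*t\}\subset\Omega_t
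\end{equation}
for all small $t>0$. We may assume that $\eta<\frac14$ and $(1+2\eta)\ell<1$. Put $\Gamma'=\{t>0,\ r\le(1+2\eta)t\}$.

Let $0\le\zeta,\zeta_1\le1$ be smooth functions of $x/t$ with the following properties. The function $\zeta$ is supported in the set \eqref{eq:inside}, and it equals $1$ where $r\le(1+\eta)t$ and $x_3\ge-c_*t$. The function $\zeta_1$ is supported in $r\le(1+\eta)t$, and it equals $1$ where $r\le t$. Shrink $t_*$ so that \eqref{eq:inside} holds and $2\delta\le c_*t$ for $t\le t_*$. Put
\[
\tilde U=\zeta U,\qquad e_{\rm in}=\zeta_1(\Box\tilde U-\tilde U^5),\qquad e_{\rm out}=(1-\zeta_1)(\Box\tilde U-\tilde U^5).
\]
These functions are smooth and compactly supported in $\Omega_t$. Proposition~\ref{prop:approx} gives
\begin{equation}\label{eq:data}
|5\tilde U^4-V|\lesssim\omega^2,\qquad|\D^j\tilde U|\lesssim\lambda^{-\frac12-j},\qquad\|\D^je_{\rm in}\|=O(\lambda^\infty).
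\end{equation}
For the last bound we used (iii) where $x_3\ge-c_*t$, and (iv) elsewhere. The function $e_{\rm out}$ is supported in $r\ge t$. By (i), both $e_{\rm out}$ and $(1-\chi)\tilde U$ are $O(t^\infty)$ together with all their derivatives.

\subsection{The free equation on the slices $\Omega_t$}
The space-time weak form of $\Box g=G$ is Lorentz invariant. In the present frame it reads
\begin{equation}\label{eq:weak}
\begin{split}
\int\D^2g\,\varphi&+\ell\int\big(\partial_3\D g\,\varphi-\D g\,\partial_3\varphi\big)\\
&+\int\big(\nabla g\cdot\nabla\varphi-\ell^2\partial_3g\,\partial_3\varphi\big)=\int G\varphi\qquad(\varphi\in\V).
\end{split}
\end{equation}
The second form is antisymmetric. The third becomes coercive on $\V$ after adding $\int g\varphi$. By the Lax--Milgram lemma and Stone's theorem, \eqref{eq:weak} with $G=0$ generates a strongly continuous group acting on $(g,\D g)\in\V\times L^2$. Its solutions satisfy
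\begin{equation}\label{eq:freeenergy}
\frac{d}{dt}\int\Big(\frac12g_t^2+\frac12|\nabla g|^2-\ell g_t\partial_3g\Big)=\int G\,\D g .
\end{equation}
Multiplication by bounded Lipschitz functions preserves $\V$. So the usual weighted form of \eqref{eq:freeenergy} gives propagation at speed at most one, also in the presence of a bounded potential. Let $\K G$ be the solution with zero data at $t=0$.

\begin{lem}\label{lem:duhamel}
Let $n\ge0$ and $t_0\le1$. Let $G\in C^n([0,t_0];L^2)$ with $\D^jG(0)=0$ for $j<n$. Then $g=\K G$ belongs to $C^n(\V)\cap C^{n+1}(L^2)$, and to $C^{n-1}(L^\infty)$ if $n\ge1$. At time $t$,
\[
\sum_{j\le n}\|\D^jg\|_{H^1}+\|\D^{n+1}g\|+\sum_{j<n}\|\D^jg\|_{L^\infty}\lesssim\sup_{t'\le t}\sum_{j\le n}\|\D^jG(t')\| .
\]
\end{lem}

\begin{proof}
Duhamel's formula gives $\D^jg=\K\D^jG$ for $j\le n$, and hence the first two bounds.

For the third we use Stampacchia's truncation argument \cite{St}. Let $j<n$ and $f=\D^jg$, and let $H$ be a large multiple of the right hand side above. By \eqref{eq:weak} and the embedding $\V\subset L^6$,
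\[
\int\big(\nabla f\cdot\nabla\varphi-\ell^2\partial_3f\,\partial_3\varphi+f\varphi\big)=\int\big(f_0\varphi+f_1\partial_3\varphi\big),
\]
with $\|f\|+\|f_0\|+\|f_1\|_{L^6}\le H$. Let $A(\theta)$ be the measure of $\{f>\theta\}$. Testing with $(f-\theta)_+\in\V$, where $\theta>0$, gives $\|(f-\theta)_+\|_{H^1}\lesssim HA(\theta)^{1/3}$. Hence
\[
A(\theta')\lesssim H^6(\theta'-\theta)^{-6}A(\theta)^2\qquad(\theta'>\theta).
\]
Since $A(H)\le1$, iteration along the levels $H+CH(1-2^{-i})$ shows that $f\le(1+C)H$ for a large constant $C$. The same applies to $-f$. Applying the bound to differences in time gives the continuity in $L^\infty$.
\end{proof}

\section{Control of the linearised flow}

We next solve
\begin{equation}\label{eq:lin}
\Box g=5\tilde U^4g+F
\end{equation}
with the boundary condition, losing only a fixed power of $\lambda$. Put
\[
k=\nu/\lambda,\qquad Y_\lambda=\lambda^{-\frac32}Y(x/\lambda),\qquad\Psi=\chi Y_\lambda,\qquad\vartheta=\min(1,\omega r).
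\]
For a solution $g$ define
\[
a_\pm=\int(g_t\pm kg)\Psi,\qquad N^2=\|g_t\|^2+\|\vartheta\nabla g\|^2+\omega^2\|g\|^2 .
\]
The weight $\vartheta$ degenerates at the bubble. For this reason no orthogonality to the functions $Z_i$ will be needed.

\begin{prop}\label{prop:lin}
There is $M_0\ge8$ such that for every $M\ge M_0$ there is $t_M>0$ with the following property. Let $0<t_0\le t_M$ and $b\in\R$. Let $F\in C((0,t_0];L^2)$ with $\mathsf F=\sup\lambda^{-M}\|F\|<\infty$. Then there is a unique $g$ with
\[
g=\K(5\tilde U^4g+F),\qquad a_+(t_0)=b,\qquad\mathsf N=\sup\lambda^{-M}N<\infty .
\]
It satisfies
\begin{equation}\label{eq:linest}
\mathsf N\lesssim\mathsf F+\lambda(t_0)^{-M}|b| ,
\end{equation}
with a constant independent of $M$ and $t_0$.
\end{prop}

\begin{proof}
All constants below are independent of $M$. Choose $t_M\le t_*$ so that $k\ge2M\omega$ on $(0,t_M]$ and $\|\Psi\|^2\ge\frac12$ there. By \eqref{eq:data}, a solution of \eqref{eq:lin} satisfies
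\[
\Box g-Vg=F',\qquad\|F'\|\lesssim\|F\|+\omega N .
\]

\smallskip
\textbf{Step 1}: \emph{The energy inequality.} Let $\beta=B(\omega x)$, where
\[
B(y)=\chi_0(2y/\ell)\,y-\ell\big(1-\chi_0(2y/\ell)\big)(0,0,1),
\]
and put $\M=\partial_t+\beta\cdot\nabla$. For $r\le\ell\delta/2$ we have $\beta=\omega x$, so that $\M$ follows the scaling of the bubble. For $r\ge\ell\delta$ we have $\M=\D$, which is tangent to the boundary. Moreover
\[
|\beta|\le\min(\ell,2\omega r),\qquad|\nabla\beta|\lesssim\omega,\qquad|\beta_t|\lesssim\omega\vartheta .
\]
In particular $\|\M g\|\lesssim N$. Define
\[
\E=\int\Big(\frac12g_t^2+\frac12|\nabla g|^2-\frac12Vg^2+g_t\,\beta\cdot\nabla g\Big).
\]
Add to \eqref{eq:freeenergy} the identity for the multiplier $(\M-\D)g$, which is compactly supported in $\Omega_t$. For the potential term use $\frac{d}{dt}\int f=\int(\M f+f\operatorname{div}\beta)$. No boundary terms occur, and we obtain
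\begin{align*}
\E'=\int\Big[&F'\M g+g_t\,\beta_t\cdot\nabla g+\frac12\big(|\nabla g|^2-g_t^2\big)\operatorname{div}\beta\\
&-\sum_{i,j}\partial_i\beta_j\,\partial_ig\,\partial_jg-\frac12(\M V+V\operatorname{div}\beta)g^2\Big].
\end{align*}
This holds first for regular solutions, and by density for those of finite energy.

For $r\le\ell\delta/2$ we have $\partial_i\beta_j=\omega\delta_{ij}$ and $\M V=-2\omega V$. There the terms containing $|\nabla g|^2$ and $g^2$ add up to $\frac\omega2(|\nabla g|^2-Vg^2)$. For $r\ge\ell\delta/2$ we have $\vartheta\sim1$ and $\omega V+|\M V|\lesssim\omega^3$. Therefore
\[
\E'=\frac\omega2\int(|\nabla g|^2-Vg^2)+O(\omega N^2+\|F\|N).
\]
Since $\frac12\int(|\nabla g|^2-Vg^2)=\E+O(N^2)$, this gives
\begin{equation}\label{eq:E}
(\E/\lambda)'\lesssim\lambda^{-1}(\omega N^2+\|F\|N).
\end{equation}
In the same way $(\|g\|^2)'=\int(2g\M g+g^2\operatorname{div}\beta)$, so that
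\begin{equation}\label{eq:L2}
\|g\|'\lesssim N .
\end{equation}

\smallskip
\textbf{Step 2}: \emph{Coercivity.} Let $h=\chi e^{-L\omega^2r^2}$. Since $|\beta|\le\min(\ell,2\omega r)$ and $\ell<1$, we can fix $L$ large and $c>0$ so that
\[
1-h^2\ge|\beta|^2+c\vartheta^2 .
\]
Completing the square gives
\[
2\E\ge\|\M g\|^2+c\|\vartheta\nabla g\|^2+\int(h^2|\nabla g|^2-Vg^2).
\]
The last integral equals
\[
\int\big(|\nabla(hg)|^2-V(hg)^2\big)+\int\big(h\triangle h-V(1-h^2)\big)g^2 .
\]
Here $|h\triangle h|\lesssim\omega^2$ and $V(1-h^2)\lesssim\lambda^2\rho^{-4}\omega^2r^2\lesssim\omega^2$. As $hg\in H^1(\R^3)$, the first term is at least $-k^2(\int hgY_\lambda)^2$. Also $k\|hY_\lambda-\Psi\|\lesssim k(\omega\lambda)^2\lesssim\omega$, and $2k\int g\Psi=a_+-a_-$. Finally $\|g_t\|\le\|\M g\|+2\|\vartheta\nabla g\|$. We conclude that
\begin{equation}\label{eq:coerc}
N^2\le C\E+C'\big(\omega^2\|g\|^2+a_+^2+a_-^2\big).
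\end{equation}

\smallskip
\textbf{Step 3}: \emph{The exponential modes.} We have $\|\Psi_t\|\lesssim\omega$ and $k'=-\omega k$. The exponential decay of $Y$ gives $\|(-\triangle-V+k^2)\Psi\|\lesssim1$. Differentiating $\int g_t\Psi$ and $k\int g\Psi$, we find
\begin{equation}\label{eq:modes}
a_\pm'=\pm ka_\pm+O\big(k\omega\|g\|+\omega N+\|F\|\big).
\end{equation}

\smallskip
\textbf{Step 4}: \emph{The a priori bound.} We prove \eqref{eq:linest}, with suprema over $(t_1,t_0]$, for solutions with $a_+(t_0)=b$ in each of two cases.
\begin{itemize}
\item[(A)] $t_1>0$ and $(g,g_t)(t_1)=(0,\alpha\Psi(t_1))$ for some $\alpha\in\R$.
\item[(B)] $t_1=0$, $g=\K(5\tilde U^4g+F)$ and $\mathsf N<\infty$.
\end{itemize}
In case (A) we have $a_-=a_+$ and $0\le\E\le a_+^2$ at time $t_1$. In case (B), Lemma~\ref{lem:duhamel} and $\tilde U^4\lesssim\lambda^{-2}$ give $\|g\|_{H^1}+\|g_t\|=O(\lambda^{M-2})$. Hence $a_-\to0$ and $\E/\lambda\to0$ as $t\to0$.

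Since $\omega$ is nonincreasing, $\int_0^t\lambda^M\,dt'\le\lambda^M/(M\omega)$. So \eqref{eq:L2} yields
\begin{equation}\label{eq:small}
\lambda^{-M}\omega\|g\|\lesssim\mathsf N/M .
\end{equation}
Put $\tilde a_\pm=\lambda^{-M}a_\pm$. By \eqref{eq:modes}, \eqref{eq:small} and $k\ge2M\omega$,
\[
\tilde a_\pm'=(\pm k-M\omega)\tilde a_\pm+O\big(k(\mathsf N/M+\mathsf F)\big),\qquad k-M\omega\ge k/2 .
\]
Integrate first $\tilde a_+$ backward from $t_0$, and then $\tilde a_-$ forward from $t_1$. This gives
\[
|\tilde a_+|+|\tilde a_-|\lesssim\mathsf A:=\lambda(t_0)^{-M}|b|+\mathsf N/M+\mathsf F .
\]
Integrating \eqref{eq:E} from $t_1$, we obtain
\[
\lambda^{-2M}\E\le C\mathsf A^2+\frac CM(\mathsf N^2+\mathsf F^2).
\]
Insert these bounds into \eqref{eq:coerc}. The result is
\[
\mathsf N^2\le C\big(\mathsf N^2/M+\mathsf F^2+\lambda(t_0)^{-2M}b^2\big).
\]
For $M_0$ large this proves \eqref{eq:linest}. Case (B) also gives uniqueness.

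\smallskip
\textbf{Step 5}: \emph{Existence.} Fix $t_1>0$ and solve \eqref{eq:lin} on $[t_1,t_0]$ with data as in (A). The map $\alpha\mapsto a_+(t_0)$ is affine. Its linear part is injective, by Step 4 with $F=0$ and $b=0$. So we can choose $\alpha$ with $a_+(t_0)=b$.

Step 4 bounds $\mathsf N$ and $\lambda(t_1)^{-M}|\alpha|$ uniformly in $t_1$. Extend the solutions by zero, and let $t_1\to0$ along a sequence for which they converge weakly-$*$ in $L^\infty L^2$. By Duhamel's formula for \eqref{eq:weak}, the pairs $(g,\D g)$ then converge weakly in $\V\times L^2$ at every time. The limit has all the required properties.
\end{proof}

\section{Nonlinear estimates and the solution in the light cone}

\begin{prop}\label{prop:nonlin}
For some $t_0>0$ there is a solution $g\in C^\infty([0,t_0];\V\cap L^\infty)$ of
\begin{equation}\label{eq:g}
\Box g=(\tilde U+g)^5-\tilde U^5-e_{\rm in}
\end{equation}
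which is supported in $\overline{\Gamma'}$ and satisfies $\|\D^jg\|_{H^1\cap L^\infty}=O(\lambda^\infty)$ for all $j$.
\end{prop}

\begin{proof}
\textbf{Step 1}: \emph{The fixed point.} Let $\mathcal X_M\subset C(L^\infty)\cap C^1(L^2)$ and $\mathcal Y_M\subset C^1(L^2)$ be the Banach spaces of functions on $(0,t_0]$ with norms
\begin{align*}
\|g\|_{\mathcal X_M}&=\sup\lambda^{-M}\big(\|g\|_{L^\infty}+\|g\|+\|\D g\|\big),\\
\|F\|_{\mathcal Y_M}&=\sup\lambda^{-M-4}\big(\|F\|+\|\D F\|\big).
\end{align*}
Let $F\in\mathcal Y_M$. Apply Proposition~\ref{prop:lin} with exponent $M+4$, and put $G=5\tilde U^4g+F$. Then $\|g\|=O(\lambda^{M+4})$, and so $\|G\|=O(\lambda^{M+2})$ by \eqref{eq:data}. Lemma~\ref{lem:duhamel} with $n=0$ gives $\|\D g\|=O(\lambda^{M+2})$. Hence $\|\D G\|=O(\lambda^M)$, and the same lemma with $n=1$ gives $g\in\mathcal X_M$. For $b=0$ this defines a linear map $\mathcal Y_M\to\mathcal X_M$ whose norm is bounded independently of $t_0$.

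Let $\mathcal N(g)=\sum_{i=2}^5\binom5i\tilde U^{5-i}g^i$. On bounded sets of $\mathcal X_M$, \eqref{eq:data} gives
\[
\|\mathcal N(g)\|+\|\D\mathcal N(g)\|\lesssim\lambda^{2M-\frac52},
\]
together with the corresponding bound for differences. Since $M\ge8$, the map $\mathcal N$ sends $\mathcal X_M$ into $\mathcal Y_{M+1}$. As a map from the unit ball of $\mathcal X_M$ to $\mathcal Y_M$ it has Lipschitz constant $O(\lambda(t_0))$. Also $\|e_{\rm in}\|_{\mathcal Y_M}\to0$ as $t_0\to0$. Taking $M=M_0$ and $t_0$ small, the contraction principle yields a solution $g\in\mathcal X_{M_0}$ of \eqref{eq:g}.

\smallskip
\textbf{Step 2}: \emph{Vanishing to infinite order.} Suppose that $g\in\mathcal X_M$. Then $F=\mathcal N(g)-e_{\rm in}\in\mathcal Y_{M+1}$. On a shorter interval $(0,t_0']$, solve \eqref{eq:lin} with exponent $M+5$, taking for $b$ the value $a_+(t_0')$ of $g$. By the uniqueness statement with exponent $M_0$, this solution is $g$. Thus $g\in\mathcal X_{M+1}$, and by induction $g\in\mathcal X_M$ for every $M$.

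\smallskip
\textbf{Step 3}: \emph{Regularity.} Let $G$ be the right hand side of \eqref{eq:g}, so that $g=\K G$. We show by induction that $G\in C^n(L^2)$ with $\|\D^jG\|=O(\lambda^\infty)$ for $j\le n$. The case $n=1$ is Step 2.

Assume this for some $n\ge1$. By Lemma~\ref{lem:duhamel}, the functions $\D^jg$ are $O(\lambda^\infty)$ in $L^2$ for $j\le n+1$, in $H^1\subset L^4$ for $j\le n$, and in $L^\infty$ for $j<n$. Consider a product $\prod\D^{j_i}g$ with $\sum j_i\le n+1$. At most one factor has $j_i\ge n$, unless $n=1$ and the product contains $(\D g)^2$. In both cases the product is $O(\lambda^\infty)$ in $L^2$. Together with \eqref{eq:data}, this proves the claim for $n+1$.

Finally, $g$ solves $\Box g=g^4\cdot g+G_1$, where $g^4$ is bounded and $G_1$ is supported in $\Gamma'$. Its data vanish at $t=0$. So $g$ is supported in $\overline{\Gamma'}$ by finite speed of propagation.
\end{proof}

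\section{Proof of Theorem~\ref{thm:main}}

\textbf{Step 1}: \emph{Return to the original frame.} On $\Gamma'$ we have $T=\gamma(t+\ell x_3)\sim t$ and $|X|\lesssim T$, because $(1+2\eta)\ell<1$. Extend $\tilde U$, $e_{\rm out}$ and $g$ by zero outside $\Gamma'$. They are then defined on $(0,T_1]\times\Omega$ for small $T_1$.

As a function of $(t,X)$, $g$ is smooth in $t$ with values in $\V\cap L^\infty$. The substitution $t=\gamma(T-\ell X_3)$ preserves this property. Indeed, for fixed $X$ a supremum in $t$ is bounded by an $H^1$ norm in $t$. Membership in $\V$ follows by approximating with finite sums of products $f_1(t)f_2(X)$, since Lipschitz functions multiply $\V$. Hence $g\in C^\infty([0,T_1];\V\cap L^\infty)$, and all its $T$-derivatives are $O(T^\infty)$. By \eqref{eq:g},
\[
\Box(\tilde U+g)=(\tilde U+g)^5+e_{\rm out}
\]
holds with the boundary condition.

\smallskip
\textbf{Step 2}: \emph{Removing the error outside the light cone.} Let $w=(1-\chi)\tilde U+g$. All its $T$-derivatives are $O(T^\infty)$ in $H^1\cap L^\infty$. On $[0,T_1]$ we solve
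\begin{equation}\label{eq:v}
\Box v=(w+v)^5-w^5-\chi_0(2T/T_1)\,e_{\rm out},\qquad(v,\partial_Tv)(T_1)=0,
\end{equation}
with the boundary condition. Lemma~\ref{lem:duhamel} applies with $\ell=0$ and with time reversed. The source in \eqref{eq:v} vanishes to infinite order at $T_1$ and has size $O(T_1^\infty)$ in $C^1(L^2)$.

For small $T_1$ the contraction principle therefore gives a solution in a small ball of $\{v\in C(L^\infty)\cap C^1(L^2):v(T_1)=0\}$. Its norm in $H^1\times L^2$ is $O(T_1^\infty)$. The induction of Step 3 in Proposition~\ref{prop:nonlin} shows that $v\in C^\infty([0,T_1];\V\cap L^\infty)$.

The function $e_{\rm out}$ vanishes in the light cone $\{r<t\}=\{|X|<T\}$. This cone contains the future of each of its points. As \eqref{eq:v} is solved backward in time, $v$ vanishes in the cone as well. It also vanishes for $|X|\ge CT_1$. Outside the cone we have $w=\tilde U+g$. Therefore
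\[
u=\tilde U+g+v
\]
is a smooth solution of \eqref{eq:main} on $(0,T_0]$, where $T_0=T_1/2$. Put $(u_0^*,u_1^*)=(v,\partial_Tv)(0)$. For small $T_1$, the assertions about the support of $u$ and the size of this pair hold. Moreover $u-\chi W_\lambda$ is bounded, so $u$ is bounded away from $(0,0)$.

\smallskip
\textbf{Step 3}: \emph{The asymptotics.} By Proposition~\ref{prop:approx}(i), the function $\tilde U-\chi W_\lambda$ and its first derivatives tend to zero uniformly as $T\to0$. Also $g\to0$ and $(v,\partial_Tv)\to(u_0^*,u_1^*)$ in the energy space. It remains to consider $\chi W_\lambda$ on a slice of constant $T$.

On such a slice $t=T/\gamma-\ell x_3$, and $x$ serves as a coordinate. Put $\bar\lambda=\lambda(T/\gamma)$. By \eqref{eq:tame}, $\lambda(t)\sim\bar\lambda$ and $\omega(t)\sim\omega(T/\gamma)$ on the support of $\chi$. At $x=\bar\lambda y$ with $y$ fixed, we have $\lambda(t)/\bar\lambda\to1$. Hence $\bar\lambda^{3/2}\nabla_x(\chi W_\lambda)$, as a function of $y$, converges pointwise to $\nabla W$. It is dominated by $C\langle y\rangle^{-2}$, so it converges in $L^2$.

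On the other hand, $|\partial_t(\chi W_\lambda)|\lesssim\omega\lambda^{1/2}\rho^{-1}$, and this function is supported in $r\le2\delta$. Its $L^2$ norm is $O((\omega\lambda)^{1/2})$, which tends to zero. Since $\partial_T=\gamma(\partial_t-\ell\partial_3)$ and $\partial_{X_3}=\gamma(\partial_3-\ell\partial_t)$, we obtain \eqref{eq:asym}.

The bubble tends weakly to zero, so the energy decouples in the limit $T\to0$. Put $I_0=\int|\nabla W|^2=\int W^6=3E(W,0)$. The bubble contributes
\[
\frac{I_0}{\gamma}\Big(\frac{\gamma^2(1+\ell^2)}6+\frac13-\frac16\Big)=\frac{\gamma I_0}{3}=\gamma E(W,0).
\]
Conservation of energy gives $E(u,\partial_Tu)=\gamma E(W,0)+E(u_0^*,u_1^*)$. This proves the theorem.\qed

\end{document}
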